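# The Leakage Exponent of Shamir's Secret Sharing

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Shamir's scheme any $k$ of the $n$ shares determine the secret, and fewer reveal nothing. If every share leaks one of $\ell$ symbols, a simple attack on $k$ shares distinguishes two secrets with advantage roughly $\kappa_\ell^k$, where $\kappa_\ell=\frac{\ell}{\pi}\sin\frac{\pi}{\ell}$. It has not been known how much the other $n-k$ shares can add.

We show that they add nothing to the exponent. For fixed $\ell$, every constant rate $k/n$, every prime field and every choice of evaluation points, the optimal advantage is $(\kappa_\ell+o(1))^k$. This remains true if each share leaks an $\ell$-dimensional quantum state. Each leakage channel has a quantum counterpart whose inputs are polynomials. List recovery of the dual code and a polarization argument show that the fidelities of the counterparts control the leakage, and an uncertainty relation bounds these fidelities by $\kappa_\ell$.

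## I. Introduction

Shamir's scheme [1] hides a secret as the constant term of a random polynomial of degree less than $k$ and distributes $n$ of its values. Benhamouda, Degwekar, Ishai and Rabin [2] asked what an adversary learns from a few bits of *every* share. One attack writes the secret as a linear combination of $k$ shares and leaks which of $\ell$ equal arcs contains each summand. Its advantage is about $\kappa_\ell^k$, where
$$\kappa_\ell:=\frac{\ell}{\pi}\sin\frac{\pi}{\ell},\qquad \kappa_2=\frac2\pi .$$
For $k=n$ this exponent is optimal [2, 3]. At a fixed rate $k/n<1$ there are exponentially many reconstructing sets, and below rate $1/2$ the shares also satisfy useful nonlinear relations. To our knowledge, the optimal exponent has not been determined at any fixed rate below one.

Earlier upper bounds address the weaker question of whether the advantage vanishes. For one-bit leakage this was shown at rates above $0.907$ [2], $0.69$ [4] and $0.668$ [5]. Sun and Wootters [6] and Nguyen [7] recently reached rates slightly below $1/2$, and Zhang, Wang and Kong [8] reached $0.489$. Results at all constant rates have concerned restricted leakage functions [7, 9] or random linear codes [10].

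Our bounds can be phrased in the language of Renes, Sutter and Hassani [11]. They certify that a channel is nearly useless by showing that its *quantum counterpart* is reliable, using an identity between trace distance for the channel and fidelity for the counterpart. They apply this to the alignment of polar codes. For secret sharing our proof involves a decoding problem for the dual Reed–Solomon code. The usual counterpart detects only linear relations, so we enlarge its input alphabet to polynomials of bounded degree.

**Contributions.** We prove that the optimal advantage is $(\kappa_\ell+o(1))^k$ at every constant rate, for classical or quantum leakage of dimension $\ell$ (Theorem IV.2). In particular it vanishes, as conjectured in [2]. We also bound the advantage for any given leakage channels by the fidelities of their counterparts (Theorem IV.1), which yields exact exponents for noisy leakage. Both results follow from a correlation inequality for Reed–Solomon codes (Theorem III.1).

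Several ingredients come from elsewhere. Gowers norms were brought to this problem in [9], and list recovery of the dual code in [6–8]. Our list-recovery bound adapts the hidden-derivative method of Brakensiek, Chen, Putterman, Zhang and Zheng [12] to rational functions. For polynomials, list sizes independent of the field are due to Jeronimo [13].

**Structure.** Section II describes the model and the published results we use. Section III introduces the counterpart and proves the correlation inequality. Section IV derives the leakage exponents, and Section V discusses limitations.

**Notation.** Throughout, $p$ is prime, $\mathbb F=\mathbb F_p$, $e(t)=\exp(2\pi it/p)$, and logarithms are natural. The polynomials over $\mathbb F$ of degree less than $k$ form the space $\mathcal P_k$. The points $x_1,\dots,x_n\in\mathbb F$ are distinct, so $p\ge n$, and always $k\le n$ and $0<\alpha\le1$. For $J\subseteq[n]$ let $V_J=\prod_{j\in J}(X-x_j)$. We write $\|\cdot\|$ for the trace norm. For matrix-valued functions $g_1,\dots,g_n$ on $\mathbb F$ put
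$$\Lambda_k(g):=\mathbb E_{f\in\mathcal P_k}\ \bigotimes_{i=1}^n g_i(f(x_i)).$$
For scalar $u$ let $\Delta_hu(x)=u(x+h)\overline{u(x)}$. "For large $n$" means that $n$ exceeds a bound depending only on the fixed constants, and not on $p$, $k$, the points or the functions. Terms $o(1)$ are uniform in the same sense.

## II. Preliminaries

### A. Secret sharing with local leakage

Suppose the $x_i$ are nonzero. To share $s$, choose $f\in\mathcal P_k$ uniformly subject to $f(0)=s$ and give $f(x_i)$ to party $i$. A *leakage channel of dimension $\ell$* is a map $\mathsf W_i:x\mapsto\rho_{i,x}$ from $\mathbb F$ to density operators on $\mathbb C^\ell$. Diagonal operators describe classical, possibly randomized, leakage. The adversary's state and advantage are
$$\omega_s=\mathbb E\Big[\bigotimes_i\rho_{i,f(x_i)}\,\Big|\,f(0)=s\Big],\qquad \mathrm{Adv}=\max_{s,s'}\tfrac12\|\omega_s-\omega_{s'}\| .$$
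Let $\mathrm{Adv}_\ell$ be the maximum of $\mathrm{Adv}$ over all channels of dimension $\ell$.

### B. Results from combinatorics

The Gowers norms are defined by $\|u\|_{U^d}^{2^d}=\mathbb E\,\Delta_{h_1}\cdots\Delta_{h_d}u(x)$. They are nondecreasing in $d$, satisfy the Gowers–Cauchy–Schwarz inequality, and are unchanged on multiplying $u$ by $e(P)$ with $\deg P<d$ [17].

**Theorem II.1** (Inverse theorem [18]). *For $d\ge1$ and $\delta>0$ there are a constant $c>0$ and finitely many $d$-step nilmanifolds with the following property. If $u:[N]\to\mathbb C$ satisfies $|u|\le1$ and $\|u\|_{U^{d+1}[N]}\ge\delta$, then $|\mathbb E_t\,u(t)\overline{\Phi(a^ty)}|\ge c$ for some $G/\Gamma$ in the list, some $a\in G$ and $y\in G/\Gamma$, and some $\Phi$ of Lipschitz norm at most $1/c$.*

**Proposition II.2** (Standard tools).

1. *[16, Prop. 6.1] Let $|u|\le1$, $S\subseteq\mathbb F$ and $\mu:S\to\mathbb F$. If $\sum_{h\in S}|\mathbb E_x\Delta_hu(x)e(-\mu(h)x)|^2\ge\beta p$, then the graph of $\mu$ contains at least $\beta^4p^3$ solutions of $z_1+z_2=z_3+z_4$.*
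2. *(Balog–Szemerédi–Gowers and Plünnecke [17]) A set $A_0$ with at least $\beta|A_0|^3$ such solutions has a subset $A$ with $|A|\ge|A_0|/K$ whose $m$-fold sumsets satisfy $|mA|\le K^m|A|$ for all $m$. Here $K$ depends only on $\beta$.*
3. *[19, Prop. 1.3] For independent variables in a finite abelian group let $\operatorname{dist}(X,Y)=H(X-Y)-\frac12H(X)-\frac12H(Y)\ge0$. There is an absolute $\theta_0>0$ such that $\operatorname{dist}(X,Y)\le\theta_0$ implies $\operatorname{dist}(X,U_L)\le1$, where $U_L$ is uniform on some subgroup $L$.*
4. *[20] Over any field, $M$ polynomials of degree at most $D$ in $v$ variables have at most $\binom{MD+v}{v}$ zero-patterns.*

## III. Correlations on Reed–Solomon Codes

For a matrix-valued function $g$ and a polynomial $P$ define
$$F(g;P):=\|\mathbb E_x\,g(x)e(-P(x))\|.$$
Let $F_d(g)$ be its maximum over $\deg P\le d$. Let $F_d^\lambda(g)$ be the same maximum restricted to those $P$ whose coefficient of $x^d$ is $\lambda$. This section proves the following inequality.

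**Theorem III.1** (Correlation inequality). *Fix $\alpha,\eta,K>0$ and $\ell\ge1$, and let $d=\lceil3/\alpha\rceil$. For large $n$, all $k\ge\alpha n$ and all $g_i:\mathbb F\to\mathbb C^{\ell\times\ell}$ with $\|g_i(x)\|\le K$,*
$$\|\Lambda_k(g)\|\le\prod_{i=1}^n\big(F_d(g_i)+\eta\big).$$

We first interpret $F$ as a fidelity. We then decompose the $g_i$ into structured pieces, called atoms. Section III.C shows that few tuples of polynomial phases contribute to $\Lambda_k$, and Section III.D shows that non-polynomial atoms are negligible. Section III.E combines these facts by induction on the degree.

### A. Counterpart of a leakage channel

Let $|\varphi_x\rangle^{BC}$ purify the outputs $\rho_x^B$ of a channel $\mathsf W$. Its *counterpart* maps a polynomial $P$ to the marginal $\sigma_P^{CD}$ of
$$|\theta_P\rangle=p^{-1/2}\sum_xe(P(x))\,|\varphi_x\rangle^{BC}|x\rangle^D .$$
For $p=2$ and linear $P$ this is the construction of [11]. As there, Uhlmann's theorem expresses the fidelity as a maximum over unitaries $V$ on $B$:
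$$\|\sqrt{\sigma_P}\sqrt{\sigma_0}\|=\max_V|\langle\theta_P|V^B|\theta_0\rangle|=\max_V\big|\operatorname{tr}[V\,\mathbb E_x\rho_xe(-P(x))]\big|=F(\mathsf W;P).$$
If $B$ is small, the counterpart must distinguish its inputs to a definite extent.

**Proposition III.2** (Uncertainty relation). *Fix $d$ and $\ell\ge2$. If $\mathsf W$ has dimension $\ell$ and $1\le\deg P\le d$, then $F(\mathsf W;P)\le\kappa_\ell+o(1)$.*

*Proof.* Choose a unitary $V$ with $F(\mathsf W;P)=\operatorname{Re}\mathbb E_x\operatorname{tr}[V\rho_x]e(-P(x))$, and let $\exp(i\theta_j)$ be its eigenvalues. Then
$$F(\mathsf W;P)\le\mathbb E_x\max_j\cos\big(\theta_j-2\pi P(x)/p\big).$$
By Weil's bound, $P(x)/p$ equidistributes modulo one, uniformly in $P$. The integrands are uniformly Lipschitz. Hence the right side equals $\frac1\pi\sum_j\sin(\gamma_j/2)+o(1)$, where $\gamma_1,\dots,\gamma_\ell$ are the gaps between consecutive angles. The gaps sum to $2\pi$, so concavity gives the claim. ∎

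### B. Atoms

**Definition III.3** (Atoms). Let $\mathcal B_0$ consist of the constant functions of modulus at most one. For $d\ge1$, a *$d$-atom* is a function $\chi:\mathbb F\to\mathbb C$ with $|\chi|\le1$ and $\Delta_h\chi\in\mathcal B_{d-1}$ for all $h$. Let $\mathcal B_d$ be the convex hull of the $d$-atoms. Let $\mathcal B_d(K)$ consist of the finite sums $\sum a_j\chi_j$ with $\chi_j\in\mathcal B_d$ and scalar or matrix coefficients satisfying $\sum\|a_j\|\le K$.

By induction, $\mathcal B_d$ is compact and closed under products, conjugation and invertible affine substitutions. It contains $\mathcal B_{d-1}$ and every $e(P)$ with $\deg P\le d$. The $1$-atoms are multiples of characters. If $d\ge2$ and $\psi$ is a $(d-1)$-atom, then
$$\Delta_h\big(\psi\,e(\lambda x^d)\big)=\psi'\,e(d\lambda hx^{d-1})\quad\text{for some }\psi'\in\mathcal B_{d-2}.\tag{1}$$

**Proposition III.4** (Properties of atoms). *Fix $d\ge1$ and $\delta,\tau>0$. There are $c,K>0$ such that the following hold for scalar functions.*

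(a) *If $\psi\in\mathcal B_{d-1}$ and $\lambda\ne0$, then $\mathbb E\,\psi(x)e(\lambda x^d)=o(1)$.*

(b) *If $|u|\le1$ and $\|u\|_{U^{d+1}}\ge\delta$, then $|\mathbb E\,u\overline\psi|\ge c$ for some $\psi\in\mathcal B_d$.*

(c) *A $d$-atom $\chi$ with $\|\chi\|_{U^d}\ge\delta$ lies in $\mathcal B_{d-1}(K)$.*

(d) *If $|u|\le1$, then some $v\in\mathcal B_d(K)$ satisfies $|v|\le1$ and $\|u-v\|_{U^{d+1}}\le\tau$.*

*Proof.* (a) For $d=1$ the mean is zero. For $d\ge2$ we may take $\psi$ to be an atom. Apply $|\mathbb Eu|^2=\mathbb E_h\mathbb E_x\Delta_hu(x)$, equation (1) and induction.

(b) Fix a smooth partition of unity on $\mathbb R/\mathbb Z$ with supports in arcs shorter than $1/3$. For one of its members $w$, the function $u(t)w(t/p)$ has $U^{d+1}$ norm bounded below. Cubes inside such an arc are the same over $\mathbb Z$ as over $\mathbb F$. Theorem II.1 therefore shows that $u$ correlates with a function
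$$\chi(t)=w(t/p)\,\Phi(a(t)\Gamma),\tag{2}$$
where $a$ is a polynomial sequence and $w$ is now supported in a real interval shorter than $1/3$. By the Arzelà–Ascoli theorem we may take $\Phi$ from a finite set of smooth functions.

It remains to show that for each filtered nilmanifold of degree at most $d$ there are $r,K$ such that every function (2) lies in $\mathcal B_d(K\|w\|_{C^r}\|\Phi\|_{C^r})$. Expand $\Phi$ in a Fourier series along the central torus $G_d/(G_d\cap\Gamma)$. The sum of the $C^r$ norms of the terms is bounded by a higher $C^{r'}$ norm of $\Phi$. So we may assume that $\Phi$ transforms by a character of $G_d$.

If $d=1$, then $\chi$ is a multiple of $e(bt)\,w(t/p)\exp(2\pi i\theta t/p)$ with $b\in\mathbb Z$ and $|\theta|\le1$. The Fourier series of the periodization of $w(y)\exp(2\pi i\theta y)$ gives the claim.

If $d\ge2$, we use the differentiation argument of [21, Sec. 7]. At most one integer representative of $h$ makes the supports overlap, so $\Delta_h\chi$ is a smooth cutoff times $\Phi\otimes\overline\Phi$ evaluated at $(a(t+h),a(t))$. This sequence is polynomial for the filtration
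$$G_0^\square=G^2,\qquad G_j^\square=\{(y,z)\in G_j^2:y^{-1}z\in G_{j+1}\}\quad(j\ge1).$$
Write its value at $0$ as $b\gamma$, with $b$ in a fixed compact set and $\gamma\in\Gamma^2$. Multiplying by $b^{-1}$ on the left and $\gamma^{-1}$ on the right moves the sequence into $G_1^\square$. The translate of $\Phi\otimes\overline\Phi$ by $b$ is invariant under the diagonal group $G_d^\square$.

Thus $\Delta_h\chi$ has the form (2) on a fixed nilmanifold of degree at most $d-1$, with norms $O(\|w\|_{C^r}^2)$ and $O(\|\Phi\|_{C^r}^2)$ uniformly in $h$. By induction, $\chi$ divided by a constant times $\|w\|_{C^r}\|\Phi\|_{C^r}$ is a $d$-atom.

(c) By (b), or trivially if $d=1$, there is $\psi\in\mathcal B_{d-1}$ with $|\mathbb E\,\overline\chi\psi|\ge c$. Then
$$\chi(x)\cdot\mathbb E\,\overline\chi\psi=\mathbb E_h\,\overline{\Delta_h\chi(x)}\,\psi(x+h)\in\mathcal B_{d-1}.$$

(d) Start with $v=0$. While $\|u-v\|_{U^{d+1}}>\tau$, part (b) gives $\psi\in\mathcal B_d$ with $\|u-v-c\psi\|_2^2\le\|u-v\|_2^2-c^2$, for a fixed $c\le1$. Projecting $v+c\psi$ pointwise onto the unit disc does not increase its distance from $u$. Replace the projection by a fixed polynomial in $z,\bar z$ that maps the disc of radius $2$ into the unit disc and approximates the projection within $c^2/8$. The squared distance still drops by $c^2/2$. The process stops after at most $2/c^2$ steps, and closure under products bounds $K$. ∎

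### C. Near-codewords of the dual code

For $\lambda\in\mathbb F^n$ and a polynomial $A$ write $\lambda(A)=\sum_i\lambda_iA(x_i)$. Dual codewords annihilate $\mathcal P_k$. We need a slightly weaker property.

**Definition III.5** (Singular vectors). A vector $\lambda$ is *$(N,r)$-singular* if there is a polynomial $Q\ne0$ of degree at most $r$ such that $\lambda$ annihilates every multiple of $Q$ of degree at most $N-r$.

The property survives decreasing $N$ or increasing $r$. A sum of $m$ vectors that are $(N,r)$-singular is $(N,mr)$-singular. We will also use that, for scalar functions and $k'\le k$, Cauchy–Schwarz over the cosets of $\mathcal P_{k'}$ gives
$$|\Lambda_k(g)|^2\le\mathbb E_{c\in\mathcal P_{k'}}\,\Lambda_k\big((\Delta_{c(x_i)}g_i)_i\big).\tag{3}$$

**Proposition III.6** (Biased phases are singular). *Fix $d\ge1$ and $\alpha,\varepsilon,C>0$. Let $n$ be large, $k\ge\alpha n$ and $\psi_i\in\mathcal B_{d-1}$. If $|\Lambda_k((\psi_i\,e(\lambda_ix^d))_i)|\ge e^{-Cn}$, then $\lambda$ is $(dk,\varepsilon n)$-singular.*

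*Proof.* For $d=1$ the average vanishes unless $\lambda$ annihilates $\mathcal P_k$. Let $d\ge2$. We may assume that the $\psi_i$ are atoms and that $\varepsilon\le\alpha$. Put $r=\lfloor\varepsilon n/7\rfloor$ and $k'=k-5r$.

By (1), (3) and induction, the vector $(\lambda_ic(x_i))_i$ is $((d-1)k,r)$-singular for at least a fraction $\frac12e^{-2Cn}$ of all $c\in\mathcal P_{k'}$. Two random elements of $\mathcal P_{k'}$ have degrees at least $k-6r$ and a gcd of degree at most $r$, except with probability at most $3p^{-r}$. Since $p\ge n$, this is less than $\frac14e^{-4Cn}$. So some pair $c_1,c_2$ has all these properties, with witnesses $Q_1,Q_2$.

Let $A_j=Q_jc_j$. Then $\lambda$ annihilates the multiples of $A_j$ of degree at most $dk-7r$, and $\deg A_1+\deg A_2\le dk-7r$. The gcd $Q$ of $A_1$ and $A_2$ has degree at most $3r$. Each multiple of $Q$ of degree at most $dk-7r$ equals $uA_1+vA_2$ with $\deg u<\deg A_2$, and $\lambda$ annihilates both summands. ∎

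**Proposition III.7** (List recovery). *For $\alpha,\eta,M>0$ there is $\varepsilon>0$ with the following property. For large $n$ and any sets $S_i\subseteq\mathbb F$ of size at most $M$, at most $e^{\eta n}$ vectors in $\prod_iS_i$ are $(\alpha n,\varepsilon n)$-singular.*

*Proof.* Let $\varepsilon\le\alpha/5$, $D=\lfloor(1-\alpha/2)n\rfloor$ and $v_i=\prod_{j\ne i}(x_i-x_j)$. If $\lambda$ is singular with witness $Q$, Reed–Solomon duality gives $v_i\lambda_iQ(x_i)=R(x_i)$ for a polynomial $R$ of degree at most $D$. So $\phi=R/Q$ satisfies $\phi(x_i)=v_i\lambda_i\in v_iS_i$ at $(1-\varepsilon)n$ or more points. Each $\phi$ accounts for at most $\binom n{\le\varepsilon n}M^{\varepsilon n}$ vectors. It therefore suffices to show that there are $n^{O(1)}$ such functions when $\varepsilon$ is small.

*Interpolation, following [12].* Put $\theta=\alpha/20$. Let $t$ and $m$ be large constants, and let $w=(1+\theta)t/\sum_{j=1}^{t-1}j^{-1}$. Write $\nu(W)$ for the number of nonnegative integer vectors $(b_2,\dots,b_t)$ of *weight* $\sum(j-1)b_j\le W$. We seek a polynomial $\Theta$ spanned by the monomials $X^aY_0^{b_0}\cdots Y_t^{b_t}$ with
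$$a<\theta mn,\qquad b_0,b_1<\theta m,\qquad \text{weight}\le wm,\qquad \sum_{j\ge2}b_j\le(1+2\theta)m .$$
On the real simplex of weight at most $wm$, the mean of $\sum_{j\ge2}b_j$ is $(1+\theta)m$. By Markov's inequality the last condition retains at least a fraction $\theta/(1+2\theta)$ of its volume. For large $m$ there are thus at least $\frac12\theta^4m^3n\,\nu(wm)$ monomials.

For every $i$ and every $y\in v_iS_i$ we require
$$\Theta\Big(x_i+T,\ y-\sum_{j=1}^t(-T)^jY_j+T^{t+1}E,\ Y_1,\dots,Y_t\Big)\equiv0\pmod{T^m}.\tag{4}$$
A monomial surviving modulo $T^m$ has $E$-degree less than $m/t$, $Y_1$-degree less than $2m$, and weight at most $(w+1)m$. For large $m$, condition (4) is therefore at most $3m^3t^{-1}\nu((w+1)m)$ linear equations. As $m\to\infty$,
$$\frac{\nu((w+1)m)}{\nu(wm)}\to(1+1/w)^{t-1}\le(3t)^{1/(1+\theta)}.$$
Choose $t$ and then $m$ large in terms of $\alpha$ and $M$. The unknowns then outnumber the equations from all of the at most $Mn$ pairs $(i,y)$, so a solution $\Theta\ne0$ exists. Its total $Y$-degree is at most $B:=\lfloor(1+4\theta)m\rfloor$.

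Let $\phi^{[j]}$ denote Hasse derivatives, and put $\Theta[\phi]=\Theta(X,\phi,\phi^{[1]},\dots,\phi^{[t]})$. The identity $\phi(x_i)=\sum_{j\ge0}(-T)^j\phi^{[j]}(x_i+T)$ and (4) give $\Theta[\phi]$ at least $(1-\varepsilon)mn$ zeros, counted with multiplicity. On the other hand, $Q^{(t+1)B}\Theta[\phi]$ is a polynomial of degree at most
$$\theta mn+B\big(D+(t+1)\varepsilon n\big)\le\big(1-\alpha/4+2(t+1)\varepsilon\big)mn.$$
For small $\varepsilon$ it follows that $\Theta[\phi]=0$.

*Counting solutions, by the power-series method of [14].* Differentiate $\Theta$ repeatedly, each time with respect to the highest $Y_j$ present. Since $B<p$, after at most $B$ steps we reach a nonzero polynomial in $X$. So for each $\phi$ this chain contains some $\Theta'(X,Y_0,\dots,Y_j)$ with $\Theta'[\phi]=0$ and $(\partial_{Y_j}\Theta')[\phi]\ne0$. Fix $\Theta'$, take $R/Q$ in lowest terms, and fix $r=\deg Q$.

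Choose $x_0\in\overline{\mathbb F}$ at which all the finitely many $\phi$ in question are regular and $\sigma:=(\partial_{Y_j}\Theta')[\phi](x_0)\ne0$. Write $\phi(x_0+T)=\sum a_uT^u$. Then $\sigma$ is a fixed polynomial in $a_0,\dots,a_j$.

For $u\ge1$, the coefficient of $T^u$ in $\Theta'[\phi]$ is $\binom{j+u}{j}\sigma a_{j+u}$ plus monomials of degree at most $B$ in earlier coefficients. In each such monomial the factors $a_{j+v}$ with $v\ge1$ satisfy $\sum v\le u$ and $v<u$, so $\sum(2v-1)\le2u-2$. By induction, for $j+u<p$ the quantity $\sigma^{2u-1}a_{j+u}$ is a fixed polynomial in $a_0,\dots,a_j$ of degree at most $B(2u-1)$.

Normalize $Q(x_0)=1$. Among normalized polynomials of degree at most $r$, only $Q$ makes the coefficients of $T^{D+1},\dots,T^{D+r}$ in its product with $\phi$ vanish. Indeed, another solution $\tilde Q$, with truncated product $\tilde R$, would satisfy $\tilde QR=\tilde RQ$. Since $D+r<p$, Cramer's rule now shows that, up to a common nonzero factor, the coefficients of $R$ and $Q$ are fixed polynomials of degree $O(n^2)$ in $a_0,\dots,a_j$.

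The zero-pattern of the at most $Mn$ quantities $R(x_i)-yQ(x_i)$ determines $\phi$, because $(1-\varepsilon)n>D+r$. Proposition II.2(4) bounds the number of patterns by $n^{O(1)}$. ∎

### D. Polarization of frequencies

Call a $d$-atom $\chi$ *$\delta$-generic* if $\|\chi\,e(-\lambda x^d)\|_{U^d}<\delta$ for every $\lambda$. Such an atom has $F_d(\chi)<\delta$. We prove the next two propositions by a joint induction on $d$.

**Proposition III.8** (Level $d$ inequality). *Fix $d\ge0$, $\ell\ge1$ and $\alpha,\varepsilon,\eta,K>0$. For large $n$, $k\ge\alpha n$ and $\ell\times\ell$ matrix-valued $g_i\in\mathcal B_d(K)$, some $(k,\varepsilon n)$-singular $\lambda$ satisfies*
$$\|\Lambda_k(g)\|\le\prod_i\big(F_d^{\lambda_i}(g_i)+\eta\big).$$

**Proposition III.9** (Generic atoms are negligible). *Fix $d\ge1$ and $\alpha,\gamma,C>0$. There is $\delta>0$ with the following property. For large $n$ and $k\ge\alpha n$, if at least $\gamma n$ of the $d$-atoms $\chi_1,\dots,\chi_n$ are $\delta$-generic, then $|\Lambda_k(\chi)|<e^{-Cn}$.*

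Proposition III.8 is trivial at level $0$, with $\lambda=0$. Here we deduce Proposition III.9 at level $d$ from Proposition III.8 at level $d-1$. The argument repeatedly adds two independent copies of a random vector, as in Arıkan's transform [15]. List recovery limits the growth of entropy, which forces some conditional distributions close to subgroups. The chain-rule step is the fibring inequality of [19].

*Proof of Proposition III.9.* For $d=1$ a $\delta$-generic atom has modulus less than $\delta$, and the claim is immediate. Let $d\ge2$, assume $\gamma\le\alpha$ and $C\ge1$, and suppose that $|\Lambda_k(\chi)|\ge e^{-Cn}$. A constant $\varepsilon$ is fixed in Step 3. Apart from the threshold for $n$, no other constant depends on it.

*Step 1: frequencies of derivatives.* By (3), a fraction at least $e^{-3Cn}$ of all $c\in\mathcal P_k$ satisfy $|\Lambda_k((\Delta_{c(x_i)}\chi_i)_i)|\ge e^{-3Cn}$. Choose $\eta$ with $2(2\eta)^{\gamma/4}<e^{-3C}$. For each such $c$, Proposition III.8 gives a $(k,\varepsilon n)$-singular vector $\lambda(c)$. By the choice of $\eta$, for all but $\gamma n/4$ indices the point $z_i(c):=(c(x_i),\lambda_i(c))$ lies in
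$$T_i:=\{(h,\mu)\in\mathbb F^2:F_{d-1}^\mu(\Delta_h\chi_i)\ge\eta\}.$$
Phases with different coefficients of $x^{d-1}$ have inner product $o(1)$. Hence $T_i$ has at most $2/\eta^2$ points above each $h$.

*Step 2: sets of small doubling.* Consider a graph $\{(h,\mu(h)):h\in S\}\subseteq T_i$ with $|S|\ge\rho p$. For $h\in S$ we have $\|\Delta_h\chi_i\,e(-\mu(h)x^{d-1})\|_{U^{d-1}}\ge\eta$, which reads
$$\mathbb E_{t_1,\dots,t_{d-2}}\Big|\mathbb E_x\,\Delta_h\Delta_{t_1}\cdots\Delta_{t_{d-2}}\chi_i(x)\ e\big(-(d-1)!\,t_1\cdots t_{d-2}\,\mu(h)x\big)\Big|^2\ge\eta^{2^{d-1}}.$$
Sum over $h\in S$, and fix nonzero $t_1,\dots,t_{d-2}$ for which the sum is at least $\frac12\rho\eta^{2^{d-1}}p$. By Proposition II.2(1) and (2), the graph contains a set $A$ with
$$|A|\ge\rho'p,\qquad|mA|\le K_1^m|A|\quad\text{for all }m,\tag{5}$$
where $\rho'$ and $K_1$ depend only on $\rho,\eta,d$. Since $A$ is a graph, every vertical fibre of $mA$ has at most $|(m+1)A|/|A|\le K_1^{m+1}$ points.

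Remove such sets from $T_i$ until the remainder projects onto a set $E_i$ of fewer than $\rho p$ values of $h$. This takes at most $2/(\eta^2\rho')$ steps. The values of a uniform $c\in\mathcal P_k$ are $k$-wise independent. So the probability that $c(x_i)\in E_i$ for $\gamma n/4$ or more indices is at most $2^n\rho^{\gamma n/4}$. Choose $\rho$ to make this at most $\frac12e^{-3Cn}$.

By pigeonholing we obtain a set $I\subseteq[n]$ with $|I|\ge(1-\gamma/2)n$, graphs $A_i\subseteq T_i$ satisfying (5), and a set $\Omega\subseteq\mathcal P_k$ of density at least $e^{-C_1n}$, such that $z_i(c)\in A_i$ for all $c\in\Omega$ and $i\in I$.

*Step 3: the entropy stops growing.* Let $Z^{(m)}$ be the sum of $m$ independent copies of $(z_i(c))_{i\in I}$, with $c$ uniform on $\Omega$. Its first components are the values of a random polynomial with density at most $e^{C_1n}$ on $\mathcal P_k$. On any $I'\subseteq I$ their entropy therefore lies in the interval
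$$\big[\min(k,|I'|)\log p-C_1n,\ \ \min(k,|I'|)\log p\big].\tag{6}$$

Put $j_0=\lceil4(C_1+1)/(\gamma\theta_0)\rceil$ and let $m\le2^{j_0}$. Given the first components, the second components lie in lists of size at most $K_1^{m+1}$. They also form the restriction to $I$ of a $(k,m\varepsilon n)$-singular vector. Multiplying that vector by the values of $V_{[n]\setminus I}$ gives an $(\alpha n/2,m\varepsilon n)$-singular vector supported on $I$, which determines the restriction. By Proposition III.7 we may fix $\varepsilon$ so small that there are at most $e^n$ possibilities.

Together with (6), this gives $H(Z^{(m)})\le H(Z^{(1)})+(C_1+1)n$. So for some power of two $m<2^{j_0}$, independent copies $Z,Z'$ of $Z^{(m)}$ satisfy
$$H(Z+Z')-H(Z)\le\gamma\theta_0n/4.\tag{7}$$

*Step 4: a subgroup appears.* Choose a set $I'\subseteq I$ of $\lceil\gamma n/2\rceil$ indices with $\delta$-generic atoms, and order $I$ so that $I'$ comes first. Let $X_i,X_i'$ have the laws of $Z_i,Z_i'$ given the values of $Z_{<i},Z'_{<i}$. The chain rule, together with the fact that conditioning reduces entropy, gives
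$$\sum_{i\in I}\mathbb E\operatorname{dist}(X_i,-X_i')\le H(Z+Z')-H(Z).$$
Choose $i\in I'$ and the conditioning values at random. By (7), $\operatorname{dist}(X_i,-X_i')\le\theta_0$ with probability at least $1/2$. By (6), $\mathbb EH(X_i)\ge\log p-2C_1/\gamma$. By (5), always $H(X_i)\le\log p+m\log K_1$. So $H(X_i)\ge\frac12\log p$ with probability $1-o(1)$. Fix an outcome with both properties, and write $X=X_i$.

Proposition II.2(3) gives a subgroup $L\le\mathbb F^2$ with $\operatorname{dist}(X,U_L)\le1$. Since
$$H(X-U_L)=\log|L|+H(X\bmod L)\ge H(X),$$
we obtain $|H(X)-\log|L||\le2$ and $H(X\mid X\bmod L)\ge\log|L|-2$. Thus $|L|=p$, and some coset of $L$ contains at least $p/8$ points of $mA_i$. The vertical fibres of $mA_i$ are bounded, so $L=\{(h,ah):h\in\mathbb F\}$ for some $a$.

Each coset of $L$ that meets $A_i$ now contributes at least $p/8$ separate points to $(m+1)A_i$. So at most $8K_1^{m+1}$ cosets meet $A_i$. Consequently there is $b$ such that $(h,ah+b)\in T_i$ for at least $\beta p$ values of $h$, where $\beta=\rho'/(8K_1^{2^{j_0}})$.

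*Step 5: contradiction.* Put $\chi=\chi_i\,e(-ax^d/d)$. For these values of $h$ we have $\|\Delta_h\chi\,e(-bx^{d-1})\|_{U^{d-1}}\ge\eta$. The Gowers–Cauchy–Schwarz inequality gives
$$\beta\eta^{2^{d-1}}\le\mathbb E_h\Big\|\chi(\cdot+h)\,\overline{\chi\,e(bx^{d-1})}\Big\|_{U^{d-1}}^{2^{d-1}}\le\|\chi\|_{U^d}^{2^{d-1}}.$$
With $\delta=\beta\eta$, this contradicts the genericity of $\chi_i$. ∎

### E. Proof of the correlation inequality

Two simple devices let us discard a few coordinates.

*Freezing.* Let $Q\ne0$, $J=\{i:Q(x_i)=0\}$ and $k'\le k-\deg Q$. The space $\mathcal P_k$ is a union of cosets $f_0+Q\mathcal P_{k'}$. On each coset the factors indexed by $J$ are constant. The others form an average $\Lambda_{k'}$, on $n-|J|$ points, of the functions $x\mapsto g_i(f_0(x_i)+Q(x_i)x)$. This substitution preserves $\mathcal B_d(K)$ and $F_d$, and it multiplies coefficients of $x^d$ by $Q(x_i)^d$.

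*Absorption.* Given $K_0,K',\eta>0$, every sufficiently small $\gamma>0$ satisfies
$$e^{\gamma n}\binom n{\le\gamma n}K'^{\,|J|}\prod_{i\notin J}\Big(t_i+\frac\eta2\Big)\le\frac12\prod_{i=1}^n(t_i+\eta)\tag{8}$$
for large $n$, all $|J|\le\gamma n$ and all $t_i\in[0,K_0]$. This holds because $(t+\eta/2)/(t+\eta)$ is bounded away from $1$ on $[0,K_0]$. The remaining half of the product absorbs any error of size at most $\eta^n/2$.

*Proof of Proposition III.8 at level $d\ge1$.* We may use Proposition III.8 at level $d-1$ and Proposition III.9 at level $d$.

*Special case.* Suppose first that
$$g_i=\sum_{\mu\in S_i}e(\mu x^d)\,g_{i,\mu},\qquad|S_i|\le M,\qquad g_{i,\mu}\in\mathcal B_{d-1}(M),\tag{9}$$
for a constant $M$. Proposition III.4(a) gives $F_{d-1}(g_{i,\mu})\le F_d^\mu(g_i)+o(1)$. Take $\gamma$ from (8) with $K_0=M^2$ and $K'=M$, and expand $\Lambda_k(g)$ as a sum over $\lambda\in\prod S_i$.

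By Proposition III.7 there is $\varepsilon'\le\min(\varepsilon,\gamma,\alpha/5)$ such that at most $e^{\gamma n}$ of these $\lambda$ are $(dk,\varepsilon'n)$-singular. By Proposition III.6 the other terms total at most $M^{2n}e^{-Cn}$, which is at most $\eta^n/2$ for a suitable $C$.

For a singular $\lambda$ with witness $Q$, freeze with $k'=k-\lceil2\varepsilon'n\rceil$. For $f\in\mathcal P_{k'}$, the polynomial $(f_0+Qf)^d-f_0^d$ is a multiple of $Q$ of degree at most $dk-\varepsilon'n$. So the product of the degree-$d$ phases is constant on each coset. The level $d-1$ inequality then bounds this term by
$$M^{|J|}\prod_{i\notin J}\big(F_d^{\lambda_i}(g_i)+\eta/2\big).$$
Inequality (8) completes the special case.

*General case.* Assume $K\ge1$. Take $\gamma\le\min(\alpha/2,\varepsilon/(2d))$ satisfying (8) with $K_0=K$ and $K'=4K$. Write $g_i=\sum a_j\chi_j$ with $d$-atoms $\chi_j$. Sample $M$ terms with probabilities proportional to $\|a_j\|$ and form the unbiased empirical average. The variance bound in Frobenius norm gives a combination $\tilde g_i$ of at most $M$ atoms, of total weight at most $K$, with
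$$\mathbb E_x\|g_i-\tilde g_i\|\le\tau:=K\sqrt{\ell/M}.$$
Write $g_i=g_i'+u_i+v_i$, where $v_i=g_i-\tilde g_i$ and $u_i$ collects the $\delta$-generic atoms of $\tilde g_i$. Expand $\Lambda_k(g)$ into $3^n$ terms.

- A term with at least $\gamma n/2$ factors $v_i$ has norm at most $(2K)^n\tau^{\gamma n/2}$, by $k$-wise independence.
- A term with at least $\gamma n/2$ factors $u_i$ has norm at most $(2K)^ne^{-Cn}$, by Proposition III.9, provided $\delta$ is small in terms of $C$.

Choose $M$ and $C$ large, and then $\delta$ small, so that these terms total at most $\eta^n/2$ and $\tau+K\delta\le\eta/4$. The last condition gives $F_d^\mu(g_i')\le F_d^\mu(g_i)+\eta/4$ for all $\mu$.

In each remaining term, the factors other than $g_i'$ occupy a set $J$ with $|J|\le\gamma n$. Freeze with $Q=V_J$ and $k'=k-|J|$. By Proposition III.4(c) the $g_i'$ have the form (9) with a larger constant, and so do their affine substitutions. Apply the special case with parameters $\varepsilon/2$ and $\eta/4$. It supplies a singular vector $\lambda'$ on $[n]\setminus J$, with a witness $Q'$.

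Set $\lambda_i=\lambda_i'/V_J(x_i)^d$ outside $J$ and $\lambda_i=0$ on $J$. This vector is $(k,\varepsilon n)$-singular with witness $V_J^dQ'$. Maximizing over cosets, the at most $2^{|J|}$ terms belonging to $J$ total at most
$$(4K)^{|J|}\prod_{i\notin J}\big(F_d^{\lambda_i}(g_i)+\eta/2\big)$$
for one such $\lambda$. Sum over $J$ and apply (8). ∎

*Proof of Theorem III.1.* We first show that scalar functions with $|u_i|\le1$ satisfy
$$|\Lambda_k(u)|\le\prod_{i\in I}\|u_i\|_{U^{d+1}}\qquad\text{whenever }|I|\le k/2.\tag{10}$$
Partition $[n]\setminus I$ into sets $I_0,\dots,I_d$ of size at most $k/2$, which the choice of $d$ allows. For $y\in\mathbb F^I$ choose $f_{j,y}\in\mathcal P_k$ with values $y$ on $I$ and $0$ on $I_j$. Replace $f$ by $f+\sum_jf_{j,y_j}$, with independent uniform $y_0,\dots,y_d$. The factors indexed by $I_j$ do not depend on $y_j$. So $d+1$ applications of Cauchy–Schwarz bound the average by the $U^{d+1}(\mathbb F^I)$ norm of $\bigotimes_{i\in I}u_i$, which is the right side of (10).

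Take $\gamma\le\alpha/3$ satisfying (8) with $K_0=K$ and $K'=2\ell^2K$. Apply Proposition III.4(d) to each matrix entry. This gives $g_i=g_i'+g_i''$, where $g_i'\in\mathcal B_d(K'')$ for a constant $K''$, and the entries of $g_i''$ have modulus at most $2K$ and $U^{d+1}$ norm at most $K\tau$.

By (10), the terms of $\Lambda_k(g'+g'')$ with at least $\gamma n$ factors $g_i''$ total at most $(4\ell^2K)^n\tau^{\gamma n}$. For small $\tau$ this is at most $\eta^n/2$, and also $F_d(g_i')\le F_d(g_i)+\eta/4$. In every other term, freeze the positions of the $g_i''$ and apply Proposition III.8 with parameter $\eta/4$. Inequality (8) completes the proof. ∎

## IV. Applications

### A. Prescribed leakage channels

**Theorem IV.1** (Secrecy from the counterpart). *Fix $\alpha,\eta>0$, $\ell\ge1$ and $\kappa\in(0,1]$. Let the channels $\mathsf W_i$ have dimension $\ell$ and satisfy $F(\mathsf W_i;P)\le\kappa$ whenever $1\le\deg P\le\lceil4/\alpha\rceil$. Put $\bar\rho_i=\mathbb E_x\rho_{i,x}$. For large $n$, all $k\ge\alpha n$ and every secret $s$,*
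$$\Big\|\omega_s-\bigotimes_i\bar\rho_i\Big\|\le(\kappa+\eta)^k .$$

*Proof.* The shares are $s+x_if(x_i)$ with $f$ uniform in $\mathcal P_{k-1}$. For $z\in\mathbb C$ define
$$g_{i,z}(x)=\bar\rho_i+z\,(\rho_{i,s+x_ix}-\bar\rho_i),\qquad\Psi(z)=\Lambda_{k-1}(g_z).$$
Then $\Psi$ is a matrix polynomial with $\Psi(0)=\bigotimes_i\bar\rho_i$ and $\Psi(1)=\omega_s$. Any $k-1$ shares are independent and uniform, so $\Psi(z)-\Psi(0)$ is divisible by $z^k$.

Let $|z|=1/\kappa$. Then $\|g_{i,z}(x)\|\le1+2/\kappa$. For constant $P$ we have $F(g_{i,z};P)=1$. For nonconstant $P$ of degree at most $\lceil4/\alpha\rceil$,
$$F(g_{i,z};P)\le|z|\kappa+|1-z|\,|\mathbb E\,e(-P)|\le1+o(1).$$
Theorem III.1, applied with rate $3\alpha/4$, gives $\|\Psi(z)\|\le(1+\eta')^n$ for any fixed $\eta'>0$ and large $n$. The maximum principle for $z^{-k}(\Psi(z)-\Psi(0))$ yields
$$\|\Psi(1)-\Psi(0)\|\le2(1+\eta')^n\kappa^k .$$
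Since $n\le k/\alpha$, a small enough $\eta'$ gives the claim. ∎

### B. The optimal attack

**Theorem IV.2** (Leakage exponent). *Fix $\alpha,\eta>0$ and $\ell\ge2$. For large $n$, every prime $p>n$, all distinct nonzero evaluation points and all $k\ge\alpha n$,*
$$\big|\mathrm{Adv}_\ell^{1/k}-\kappa_\ell\big|\le\eta .$$
*The lower bound is attained by deterministic classical leakage from $k$ shares.*

*Proof.* The upper bound follows from Proposition III.2 and Theorem IV.1.

For the lower bound we use the known attack on additive sharing (cf. [3]). Lagrange interpolation gives $s=\sum_{i\le k}y_i$, where $y_i=b_if(x_i)$ and $b_i\ne0$. Party $i\le k$ leaks the index $L_i$ with $y_i\in[L_ip/\ell,(L_i+1)p/\ell)$. For a uniform secret, the $y_i$ are independent and uniform. Hence the statistic
$$T=\prod_{j\le k}\exp\big(-2\pi i(L_j+\tfrac12)/\ell\big)$$
satisfies $|\mathbb E\,e(s)T|=(\kappa_\ell+O(\ell/p))^k$. On the other hand, $\mathbb E\,e(s)=0$, so
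$$|\mathbb E\,e(s)T|\le\max_s\big|\mathbb E[T\mid s]-\mathbb E[T\mid s=0]\big|\le2\,\mathrm{Adv}_\ell .$$
Taking $k$th roots gives the claim. ∎

**Example IV.3** (Noisy one-bit leakage). Suppose the adversary chooses one bit of each share and observes it through a $\mathrm{BSC}(\beta)$ with $\beta<1/2$. The noise multiplies $F(\mathsf W_i;P)$ by $1-2\beta$, up to $o(1)$, for nonconstant $P$. It multiplies each factor in the attack above by the same amount. The optimal advantage is therefore $\big(\frac2\pi(1-2\beta)+o(1)\big)^k$. For a $\mathrm{BEC}(\beta)$ with $\beta<1$, set $T=0$ when an erasure occurs. The same argument gives $\big(\frac2\pi(1-\beta)+o(1)\big)^k$.

**Remark IV.4** (Corrupted parties). Suppose the adversary also holds $t$ complete shares, with $k-t\ge\alpha n$. These shares are independent of the secret. Conditioned on them and on the secret, the other shares are invertible affine images of the values of a uniform element of $\mathcal P_{k-t-1}$. The proofs above then give the optimal advantage $(\kappa_\ell+o(1))^{k-t}$.

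## V. Conclusion

At every constant rate, the best local leakage attack on Shamir's scheme has the same exponent as the best attack on $k$ shares alone. Neither the remaining shares, nor the choice of evaluation points, nor quantum outputs change it. The constant $\kappa_\ell$ is the largest fidelity that the counterpart of an $\ell$-dimensional channel can have, in the limit of large $p$.

The theorem concerns a fixed dimension $\ell$ and channels that act independently, without interaction or shared entanglement. The proof gives no useful bound on how large $n$ must be. It remains open whether the subexponential factor can be made polynomial, and how fast $\ell$ may grow with $n$. The attack has constant advantage once $\ell$ is of order $\sqrt k$, which marks the natural limit for such an extension.
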